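\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rp}[1]{\mathbb{RP}^{#1}}
\newcommand{\slk}{\operatorname{sl}}

\begin{document}
\title{Rasmussen invariants for knots in closed $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Rasmussen's $s$-invariant, over any field, extends to the knots in a homology class of a closed oriented $3$-manifold $Y$ if and only if the class has zero intersection with every embedded sphere. The largest extension detects the Thurston norm. It also satisfies a slice-Bennequin inequality for a family of tight contact structures, some of which have vanishing Heegaard Floer contact invariant. The main ingredient is an adjunction inequality for $s$ in $S^1\times Y$, which we obtain from the $4$-ball by passing to finite covers.
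\end{abstract}
\maketitle

\section{Introduction}

Rasmussen's invariant \cite{Ras} has been carried beyond $S^3$ one family of manifolds at a time: to the solid torus \cite{GLW}, to thickened surfaces \cite{DKK}, to connected sums of $S^1\times S^2$ \cite{MMSW}, and to $\rp3$ \cite{MW,Chen,Rus26}. Manolescu and Willis \cite{MW} list its definition in a general $3$-manifold as an open problem, and Chen \cite{Chen} asks about versions based on the Bar-Natan deformation in manifolds other than $\rp3$. In this paper we decide exactly when an extension with the usual formal properties exists.

Fix a field, and let $s$ be the Rasmussen invariant over it; in characteristic $2$ it comes from the Bar-Natan deformation. Let $Y$ be a closed, connected, oriented $3$-manifold and $h\in H_1(Y;\Z)$. Choose a base knot $R$ in the class $h$, taking the unknot $U$ if $h=0$. A \textbf{marked knot} is a pair $(K,\alpha)$, where $K$ is an oriented knot and $\alpha$ is a $2$-chain with boundary $K-R$, considered modulo boundaries. In a rational homology sphere the marking is unique. A \textbf{Rasmussen invariant} for the class $h$ is a real-valued function $\nu$ on marked knots with the following properties.
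\begin{itemize}
\item[(R1)] If $C\subset I\times Y$ is a smooth, connected, oriented cobordism from $K_0$ to $K_1$, then $|\nu(K_1,\alpha+[C])-\nu(K_0,\alpha)|\le 2g(C)$.
\item[(R2)] $\nu(K\#J,\alpha)=\nu(K,\alpha)+s(J)$ for every knot $J\subset S^3$.
\item[(R3)] $\nu(R,0)=0$.
\end{itemize}

\begin{theorem}\label{thm:main}
The class $h$ carries a Rasmussen invariant if and only if its intersection number with every embedded $2$-sphere in $Y$ is zero. In that case the following hold.
\begin{enumerate}
\item There are a largest Rasmussen invariant $s_Y^+$ and a smallest one $s_Y^-$, both with values in $2\Z$. Their average $s_Y$ is an integer-valued Rasmussen invariant, and $s_{-Y}=-s_Y$.
\item If $h$ is torsion, then $s_Y^+(K)=\min_\alpha s^+_Y(K,\alpha)$ and $s_Y^-(K)=\max_\alpha s^-_Y(K,\alpha)$ are finite. They and their average $s_Y(K)$ satisfy \textup{(R1)--(R3)} with the markings erased, and $s_{-Y}(K)=-s_Y(K)$.
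\end{enumerate}
\end{theorem}

The condition on $h$ holds for every torsion class, and for every class if $Y$ has no $S^1\times S^2$ summand. For a null homologous knot, $s_Y(K)$ involves no choices. It equals $s(K)$ if $K$ is local, and $|s_Y(K)|\le 2g(\Sigma)$ for every connected oriented surface $\Sigma\subset I\times Y$ bounded by $K$. For $Y=\rp3$ and rational coefficients, the invariant of \cite{MW} lies between $s_Y^-$ and $s_Y^+$ in both homology classes, by \cite[Theorems 1.2 and 1.5]{MW}.

The invariant $s^+_Y$ is the minimum of a weight over cobordisms with cone points, and the difficulty is to show that this weight is bounded below. The bound comes from the next theorem. Let $x$ denote the Thurston norm on $H_2(Y)$, and write classes in $H_2(S^1\times Y)$ as $a+S^1\times h$, with $a\in H_2(Y)$ and $h\in H_1(Y)$.

\begin{theorem}\label{thm:adj}
Suppose a knot $J\subset S^3$ bounds a smooth, connected, oriented surface $\Sigma$ in $(S^1\times Y)\setminus \operatorname{int}B^4$ in the class $a+S^1\times h$, where $h$ has zero intersection with every embedded sphere in $Y$. Then
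\[
s(J)\le 2g(\Sigma)-[\Sigma]\cdot[\Sigma]-x(a).
\]
\end{theorem}

Earlier adjunction inequalities for $s$ concern manifolds such as $\#^k\overline{\mathbb{CP}}{}^2$ \cite{MMSW,Ren} and certain $2$-handlebodies \cite{RW}. Here the manifold is closed and $b_2^+=b_1(Y)$ is arbitrary. Theorem \ref{thm:adj} also lets us evaluate the new invariant. The second statement below is an analogue of Rasmussen's formula for positive knots.

\begin{theorem}\label{thm:compute}
\begin{enumerate}
\item For every null homologous marked knot $(K,\alpha)$ and every $a\in H_2(Y)$,
\[
\lim_{n\to\infty}\frac{s_Y^+(K,\alpha+na)}{n}=x(a).
\]
\item Let $Y$ fiber over the circle with connected fibers of positive genus, and let $R$ be positively transverse to the fibers. Suppose the knot $K$ is obtained from $R$ by inserting $c$ positive half twists along arcs in distinct fibers, and let $\alpha$ be the class of the corresponding $c$ bands. Then $s_Y^+(K,\alpha)=c$.
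\end{enumerate}
\end{theorem}

Hedden and Raoux \cite{HR21} conjectured that every tight contact structure satisfies the slice-Bennequin inequality in $I\times Y$, and proved it when the Ozsv\'ath--Szab\'o contact invariant is nonzero. Our method gives further cases.

\begin{theorem}\label{thm:contact}
Let $Y$ fiber over the circle with connected fibers of positive genus. Let $\xi$ be a tight, positive, cooriented contact structure preserved by a flow transverse to the fibers. Then $s_Y^+(K,\alpha)\ge \slk(K,\alpha)+1$ for every null homologous transverse knot $K$. Moreover,
\[
\slk(L,[\Sigma])\le-\chi(\Sigma)
\]
whenever a transverse link $\{1\}\times L$ bounds a smooth oriented surface $\Sigma\subset I\times Y$ with no closed components.
\end{theorem}

For example, let $F$ have genus at least $2$, and take the $S^1$-invariant contact structure on $F\times S^1$ whose dividing set is three parallel essential separating curves. It is tight \cite{Gir01} and has positive Giroux torsion, so its contact invariant vanishes \cite{GHV}. To our knowledge the conjecture was open for this structure.

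The definition of $s_Y^+$ is modeled on the lasagna $s$-invariant of Ren and Willis \cite{RW}, which is defined for all $4$-manifolds but may equal $-\infty$. The pair $s_Y^\pm$ resembles the pairs of invariants in \cite{MMSW,HR20}. The bound $|s(J)|\le 2g$ for a local knot in $I\times Y$ is known from the virtual Rasmussen invariant \cite{DKK,Rus16}, and it would suffice for Theorem \ref{thm:main} when $h=0$. For smooth closed surfaces in $S^1\times Y$ with $Y$ irreducible, Theorem \ref{thm:closed} below recovers, without gauge theory, an inequality of Kronheimer \cite{Kro}; see also \cite{FV,Nag}. Our use of virtual fibering follows Friedl and Vidussi \cite{FV}. Covering spaces were applied to concordance of local knots by Boden and Nagel \cite{BN}, and the final reduction to a closed braid is in the spirit of Rudolph \cite{Rud}. We do not construct a chain complex for knots in $Y$, and we do not give an algorithm for computing $s_Y$.

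\textbf{Organization of the paper.} Section \ref{sec:singular} introduces singular surfaces and their weights. Section \ref{sec:adj} proves Theorem \ref{thm:adj}. In Section \ref{sec:invariant} we define $s_Y^\pm$ and prove Theorems \ref{thm:main} and \ref{thm:compute}. Section \ref{sec:contact} proves Theorem \ref{thm:contact}, and Section \ref{sec:further} lists some questions.

\section{Singular surfaces and their weights}\label{sec:singular}

All manifolds, links and surfaces are oriented, homology is taken with integer coefficients, and $I=[0,1]$. We use only the following properties of $s$; see \cite{Ras,MTV,LS} for the first two and \cite{Pla,Shu,Lew} for the third.
\begin{itemize}
\item[(S1)] $s$ is even and additive under connected sum. It is unchanged by reversal and changes sign under mirroring.
\item[(S2)] $|s(J_0)-s(J_1)|\le 2g$ if $J_0$ and $J_1$ cobound a connected genus $g$ surface in $I\times S^3$.
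\item[(S3)] $s(J)\ge \slk(J)+1$ if the knot $J$ is a closed braid.
\end{itemize}
Here the self-linking number $\slk$ of a closed braid is its writhe minus its number of strands. Every transverse link in the standard contact $S^3$ is transversely isotopic to a closed braid, and the two notions of $\slk$ agree \cite{Ben}.

\begin{definition}
A \textbf{singular surface} in a $4$-manifold $X$ is a compact, properly embedded surface $S$ which is smooth except at finitely many interior points. Near each such point $p$, it is the cone on a knot $J_p$ in the boundary of a small ball. Its \textbf{weight} is
\[
w(S)=-\chi(S)+\sum_p s(J_p).
\]
Summing over the components $S_i$ of $S$, we also put
\[
w_+(S)=\sum_{\partial S_i\ne\emptyset}w(S_i)+\sum_{\partial S_i=\emptyset}\max\{w(S_i),0\}.
\]
\end{definition}

Both numbers are preserved by orientation-preserving embeddings of $X$. The \textbf{class} of a singular cobordism $\Sigma\subset I\times Y$ from $K_0$ to $K_1$ is its projection to $Y$, a $2$-chain with boundary $K_1-K_0$, considered modulo boundaries. Classes add under composition, and the class of a self-cobordism lies in $H_2(Y)$. Every class contains a smooth connected cobordism. A connected cobordism between knots has weight $2g(\Sigma)+\sum_ps(J_p)$.

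\begin{lemma}\label{lem:slide}
Let $\Sigma$ be a connected singular cobordism from a knot $K_0$ to a knot $K_1$, with singular knots $J_1,\dots,J_r$. Then there is a smooth connected cobordism of the same genus and class from $K_0\#J_1\#\cdots\#J_r$ to $K_1$. Also, for any $K\subset Y$ and $J\subset S^3$ there are singular annuli from $K$ to $K\#J$ and from $K\#J$ to $K$, of weights $s(J)$ and $-s(J)$, which are products outside a ball.
\end{lemma}

\begin{proof}
Join the singular points to the incoming boundary by disjoint arcs in $\Sigma$, and delete regular neighborhoods of the arcs. This proves the first statement. Reversing the process for $I\times(K\#J)$ gives the first annulus. For the second, go in the same way from $K\#J$ to $K\#J\#(-J)$, where $-J$ is the concordance inverse, and follow with the usual concordance to $K$.
\end{proof}

\begin{lemma}\label{lem:ball}
If a singular surface $S\subset B^4$ bounds a transverse link $L$, then $w_+(S)\ge\slk(L)$.
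\end{lemma}

\begin{proof}
Discarding closed components does not increase $w_+$. So assume there are none, and that $L$ is a nonempty closed braid with $\ell$ components. Adding $\ell-1$ positive crossings turns $L$ into a knot $J$ with $\slk(J)=\slk(L)+\ell-1$. The corresponding bands turn $S$ into a connected surface $S'$ with $w(S')=w(S)+\ell-1$. Removing a small ball around a smooth point of $S'$ gives a cobordism from the unknot to $J$ of weight $w(S')+1$. Hence $s(J)\le w(S')+1$ by Lemma \ref{lem:slide}, (S1) and (S2). Now apply (S3).
\end{proof}

The reason for using $w_+$ is its behavior under the following operations.

\begin{lemma}\label{lem:ops}
\begin{enumerate}
\item Passing to the preimage in a $d$-fold cover multiplies $w_+$ by $d$.
\item Cutting $X$ along a hypersurface transverse to $S$ does not increase $w_+$.
\item Let $A\subset S$ be a compact subsurface without singular points. Replace it by a smooth connected surface $A'$, attached along the same frontier, which meets $\partial X$ if $A$ does. Then $w_+$ increases by at most $|\chi(A)-\chi(A')|$.
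\end{enumerate}
In particular, adding a tube or resolving a transverse double point increases $w_+$ by at most $2$.
\end{lemma}

\begin{proof}
For (1), a degree $j$ cover of a component has $j$ times its weight, and is closed exactly when the component is. For (2), cutting does not decrease $\chi$, and all pieces of a component that is cut have boundary. For (3), the components meeting $A$ are replaced by one component. Its weight is the sum of their weights plus $\chi(A)-\chi(A')$, and it is closed only if they all were.
\end{proof}

The next lemma puts a surface in a prescribed position along a hypersurface, at a cost which is negligible in a large cyclic cover.

\begin{lemma}\label{lem:straighten}
Let $M\subset X$ be a connected, nonseparating, properly embedded hypersurface in a compact $4$-manifold, transverse to a singular surface $S$. Let $T'\subset M$ be a nonempty properly embedded $1$-manifold which agrees with $T=S\cap M$ near $\partial M$, and suppose that $T'-T$ is null homologous in $M$. Then there is a constant $c$ with the following property. For every $N$, the $N$-fold cyclic cover of $X$ dual to $M$ contains a singular surface $S'$ such that
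\begin{enumerate}
\item $S'$ has the same boundary as the preimage of $S$, and their difference is null homologous;
\item $S'$ meets one lift of $M$ transversely in $T'$;
\item $w_+(S')\le Nw_+(S)+c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $T$ and $T'$ are homologous, there is a smooth cobordism $C\subset M\times I$ between them which is a product near $\partial M\times I$. We make it connected by adding tubes. In a collar $M\times[-1,1]$ of one lift of $M$, replace $T\times[-1,1]$ by $C$ followed by its reflection. The two halves cancel in homology, and their union is connected because $T'\ne\emptyset$. Lemma \ref{lem:ops} gives (3).
\end{proof}

\section{An adjunction inequality in $S^1\times Y$}\label{sec:adj}

For $a\in H_2(Y)$ and $h\in H_1(Y)$, let $\langle a,h\rangle$ be the intersection number of $a$ and $S^1\times h$ in $S^1\times Y$. Thus $a+S^1\times h$ has square $2\langle a,h\rangle$. We call $h$ \textbf{admissible} if it pairs to zero with every embedded sphere in $Y$.

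\begin{theorem}\label{thm:closed}
Let $S\subset S^1\times Y$ be a closed singular surface in the class $a+S^1\times h$, with $h$ admissible. Then
\[
w_+(S)\ge x(a)+[S]\cdot[S].
\]
\end{theorem}

We use these facts about $3$-manifolds, in addition to geometrization. A general reference is \cite{AFW}.
\begin{itemize}
\item[(T1)] The Thurston norm is multiplicative under pullback to finite covers \cite[Corollary 6.13]{Gab}. It is additive under connected sum, and under splitting an irreducible manifold along incompressible tori \cite[Proposition 3.5]{EN}.
\item[(T2)] Fibers minimize the norm. Every nonzero integral class in the open cone over a fibered face is a positive multiple of the class of a connected fiber, and $x$ is linear on the closed cone \cite{Thu}.
\item[(T3)] Let $Y$ be irreducible, and either hyperbolic or with a hyperbolic JSJ piece. Then any $a\in H_2(Y)$ pulls back, in some finite cover, to a class in the closed cone over a fibered face \cite{Ago08,Ago13,Wis,PW}.
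\item[(T4)] A closed aspherical $3$-manifold has a finite cover with $b_1>0$ \cite{Ago13,AFW}.
\end{itemize}

Define the \textbf{defect} of $S$ to be
\[
\delta(S)=x(a)+[S]\cdot[S]-w_+(S).
\]
By (T1) and Lemma \ref{lem:ops}, it is multiplicative under finite covers of either factor of $S^1\times Y$. So if it is positive, it stays positive after passing to a large cover and making a modification whose cost is small compared with the degree. We will use this repeatedly to reach a surface in $B^4$.

We start with a local model. Let $D$ be a disk and $F$ a closed connected surface of genus $g\ge1$.

\begin{proposition}\label{prop:product}
Let $Z\subset F$ be a set of $k$ signed points whose signs add up to $n$. Let $S\subset D\times F$ be a singular surface with boundary $\partial D\times Z$, such that $S-D\times Z$ represents $m[F]$ with $m\ge1$. Then
\[
w_+(S)\ge m(2g-2+2n)-k.
\]
\end{proposition}

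\begin{proof}
Choose $z\in F\setminus Z$ such that $S$ is transverse to $D\times\{z\}$. There are $m+e$ positive and $e$ negative intersection points, for some $e\ge 0$. Let $F'\to F$ be a connected cover of degree $d$, so that its genus $g'$ satisfies $2g'-2=d(2g-2)$. Lift $S$ to $D\times F'$, and choose one lift $z'$ of $z$. Add $e$ tubes along arcs in $D\times\{z'\}$ to cancel the negative intersections with that disk. Then remove $D\times B$, where $B$ is a small open disk around $z'$. With $F^\circ=F'\setminus B$, we obtain $S'\subset D\times F^\circ$ such that
\begin{equation}\label{eq:upper}
w_+(S')\le d\,w_+(S)+2e+m.
\end{equation}
Its boundary consists of $m$ curves $\{pt\}\times\partial F^\circ$ and $dk$ curves $\partial D\times\{pt\}$. We slide the latter across the corner into the solid torus $D\times\partial F^\circ$, where they become meridians encircling the former.

Let $r=2g'+1$. Identify $D\times F^\circ$, preserving orientation, with a tubular neighborhood in $B^4$ of the pushed-in genus $g'$ Seifert surface of the positive torus knot $T_{2,r}$. Then $S'$ is properly embedded in $B^4$. Its boundary consists of $m$ parallel copies of $T_{2,r}$ with the zero framing, together with $dk$ meridians around all of them. The linking numbers of these meridians with $T_{2,r}$ are $\pm1$ and add up to $dn$.

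We write this link as a closed braid. The $m$-fold blackboard parallel of $\sigma_1^r$ has $2m$ strands and writhe $rm^2$. Correcting the framing by $r$ negative full twists on $m$ strands lowers the writhe to $rm$. A meridian of sign $\pm1$ is a new outer strand which passes over the previously added ones, circles $m$ parallel strands, and returns. It adds one strand and changes the writhe by $\pm2m$. By Lemma \ref{lem:ball},
\[
w_+(S')\ge rm-2m+2mdn-dk=d\bigl(m(2g-2+2n)-k\bigr)+m.
\]
Compare this with \eqref{eq:upper}, divide by $d$, and let $d\to\infty$.
\end{proof}

\begin{proposition}\label{prop:fibered}
Theorem \ref{thm:closed} holds if $Y$ fibers over the circle with fiber $F$ and $a=m[F]$ with $m\ge1$.
\end{proposition}

\begin{proof}
Put $n=\langle[F],h\rangle$, so that $x(a)+[S]\cdot[S]=m(2g-2+2n)$. Suppose that $\delta(S)>0$. The group $H_1(Y)$ is generated by sections of the fibration. So $h$ is represented by a nonempty link $L$ transverse to the fibers, whose components may run in either direction.

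Apply Lemma \ref{lem:straighten} with $M=\{pt\}\times Y$ and $T'=L$. For large $N$ the defect is still positive. After renaming $m$ and cutting along $M$, we have a singular cobordism $\Sigma\subset I\times Y$ from $L$ to itself such that $\Sigma-I\times L$ represents $m[F]$ and
\begin{equation}\label{eq:violate}
w_+(\Sigma)<m(2g-2+2n).
\end{equation}
We may assume that $\Sigma$ is a product near its ends.

Let $F_0$ be a generic fiber, $Z=L\cap F_0$ and $k=|Z|$. The tangles $\Sigma\cap(I\times F_0)$ and $I\times Z$ are homologous in $I\times F_0$, because $[F]$ has a representative disjoint from $F_0$. Apply Lemma \ref{lem:straighten} with $M=I\times F_0$ and $T'=I\times Z$, and cut along the distinguished lift of $M$. The $N$-fold cyclic cover of $Y$, cut along a fiber, is $I\times F$. The lift of $L$ is a braid in it, so we can choose the product structure to make this braid vertical.

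The result is a singular surface $\Sigma_N\subset D\times F$, where $D=I\times I$, with boundary $\partial D\times Z$ and
\[
w_+(\Sigma_N)\le Nw_+(\Sigma)+c.
\]
The cycle $\Sigma_N-D\times Z$ represents a multiple of $[F]$. Regluing the cut and using Lemma \ref{lem:straighten}(1) shows that this multiple is $Nm$. Proposition \ref{prop:product} gives
\[
Nw_+(\Sigma)+c\ge Nm(2g-2+2n)-k.
\]
As $c$ and $k$ do not depend on $N$, this contradicts \eqref{eq:violate}.
\end{proof}

\begin{proposition}\label{prop:hyperbolic}
Theorem \ref{thm:closed} holds if $Y$ is as in \textup{(T3)}.
\end{proposition}

\begin{proof}
After passing to a finite cover, $a$ lies in the closed cone over a fibered face. Choose an integral class $b$ in the open cone, and an embedded surface $B\subset Y$ representing it. For all $N\ge1$ the class $Na+b$ is fibered, and $x(Na+b)=Nx(a)+x(b)$.

Place $B$ in a slice $\{pt\}\times Y$, transverse to $S$. In the $N$-fold cover of the circle factor, take the preimage of $S$ together with one lift of $B$, and resolve their intersections. The number of intersections does not depend on $N$. We obtain a surface in the class $Na+b+S^1\times h$ with $w_+\le Nw_+(S)+c$ for a constant $c$. By Proposition \ref{prop:fibered},
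\[
Nw_+(S)+c\ge Nx(a)+x(b)+N[S]\cdot[S]+2\langle b,h\rangle .
\]
Divide by $N$ and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Suppose that $\delta(S)>0$. We will produce a surface which contradicts Proposition \ref{prop:hyperbolic}.

\emph{Step 1: choosing the pieces.} Cut $Y$ along finitely many disjoint spheres into punctured copies of irreducible closed manifolds $P_i$, which we call the pieces. The only consequence of admissibility that we need is that $h$ pairs to zero with these spheres. The decomposition and this condition both lift to finite covers.

Given connected finite covers $P_i'\to P_i$, there is a connected finite cover of $Y$ in which every piece over $P_i$ is a copy of $P_i'$. Indeed, $\pi_1(Y)$ is the free product of the groups $\pi_1(P_i)$ and a free group. Let it act on the product of the coset spaces of the covers $P_i'$, with $\pi_1(P_i)$ acting on the $i$th factor, and take one orbit. By geometrization and (T4), we may therefore assume that each $P_i$ is either $S^3$ or aspherical with $b_1>0$.

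The second homology of the punctured pieces surjects onto $H_2(Y)$. Thus $a$ determines classes $a_i\in H_2(P_i)$, and $x(a)\le\sum_i x(a_i)$.

\emph{Step 2: drilling.} For each aspherical $P_i$, choose a surjection $\varphi_i\colon\pi_1(P_i)\to\Z$ of which the Poincar\'e dual of $a_i$ is a multiple. Its kernel is nontrivial. So there is a knot $\gamma_i$ in the punctured piece which is homotopically essential in $P_i$ and has $\varphi_i(\gamma_i)=0$. Make $S$ transverse to the torus $S^1\times\gamma_i$. Their algebraic intersection number is $\langle a,\gamma_i\rangle=0$.

Take a cover of $Y$, of some degree $d$, whose pieces over each aspherical $P_i$ are the $N$-fold cyclic covers given by $\varphi_i$. There are $d/N$ such pieces over $P_i$. In each of them choose one lift of $\gamma_i$; it maps homeomorphically to $\gamma_i$. Cancel the intersections of the lifted surface with the chosen tori by adding tubes along arcs in those tori. This preserves the homology class and increases $w_+$ by at most $cd/N$, with $c$ independent of $N$ and $d$. The defect before tubing is $d\,\delta(S)$, so for large $N$ it remains positive.

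We rename this cover $Y$ and its pieces $P_j$. Now $S$ misses $S^1\times\gamma_j$ for an essential knot $\gamma_j$ in each aspherical piece. By general position it also misses $S^1\times\{pt\}$ for a point in each spherical piece. Let $M_j$ be the exterior in $P_j$ of this knot or point, and let $W\subset Y$ be the exterior of all of them. Then $S\subset S^1\times W$.

A generic slice of $S$ pairs to zero with each cutting sphere. It is therefore homologous in $W$ to a nonempty link $L$ disjoint from these spheres. By Lemma \ref{lem:straighten}, we may assume that a slice of $S$ equals $L$, and the defect is still positive. Cutting along this slice gives a cobordism $\Sigma\subset I\times W$ from $L$ to $L$. Write the class of $\Sigma-I\times L$ as a sum of classes carried by the punctured $M_j$, and let $b_j\in H_2(M_j)$ be their images. The image of $b_j$ in $H_2(P_j)$ is $a_j$.

\emph{Step 3: changing the manifold.} If $P_j$ is aspherical, then $M_j$ is irreducible, since $\gamma_j$ lies in no ball. It is not a solid torus, so its boundary is incompressible. Glue all these $M_j$ to the exterior of a hyperbolic link with the right number of components, and call the resulting closed manifold $Y'$. If there are no aspherical pieces, let $Y'$ be any closed hyperbolic manifold. The remaining $M_j$ are balls, and we embed them disjointly in the rest of $Y'$. The manifold $Y'$ is as in (T3).

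The class $a'=\sum_jb_j\in H_2(Y')$ satisfies
\begin{equation}\label{eq:norm}
x(a')\ge\sum_jx(a_j)\ge x(a).
\end{equation}
To see the first inequality, use (T1) to bound $x(a')$ below by the sum, over the aspherical pieces, of the norms of the classes $b_j$ in $H_2(M_j,\partial M_j)$. A surface representing $b_j$ there has null homologous boundary in the torus $\partial M_j$. It can be closed up with disks and annuli, without increasing its Thurston complexity, to a surface representing $a_j$ in $P_j$.

Attach $4$-dimensional $1$-handles to the top of $[0,1]\times\bigsqcup_j M_j$, one for each cutting sphere, along the two corresponding punctures. The top boundary becomes $W$. This $4$-manifold embeds in $[0,2]\times Y'$, preserving orientation: use the given inclusions of the $M_j$, and run the handles along arcs in $[1,2)\times Y'$. By general position the arcs miss each other and $[1,2]\times L$.

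Place $\Sigma$ in a thin collar of the top boundary $W$, chosen to be vertical near $L$. Extend it vertically to $\{0,2\}\times L$, and glue the two ends. This gives $S'\subset S^1\times Y'$ in the class $a'+S^1\times L$. It is homeomorphic to $S$ and has the same singular knots, so $w_+(S')=w_+(S)$. Both $S$ and $S'$ have self-intersection $2\sum_j\langle b_j,L\cap M_j\rangle$. By \eqref{eq:norm}, $\delta(S')\ge\delta(S)>0$. This contradicts Proposition \ref{prop:hyperbolic}.
\end{proof}

Theorem \ref{thm:closed} says nothing when its right side is negative. A connected sum removes this limitation.

\begin{corollary}\label{cor:connected}
If the surface $S$ in Theorem \ref{thm:closed} is connected, then
\[
w(S)+2\ge x(a)+[S]\cdot[S].
\]
\end{corollary}

\begin{proof}
Let $G$ be a closed surface of large genus, and put $t=-\chi(G)$. Since $S$ misses $S^1\times\{pt\}$ for a generic point, we can regard it as a surface in $S^1\times\bigl(Y\#(G\times S^1)\bigr)$. The class $h$ remains admissible, because an embedded sphere in a connected sum can be surgered into spheres in the summands. Tube $S$ to a copy of $G$. The result is connected, has weight $w(S)+t+2$, and has the same self-intersection as $S$. So
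\[
\max\{w(S)+t+2,0\}\ge x(a)+t+[S]\cdot[S].
\]
For large $t$ the right side is positive, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adj}]
Cap off $\Sigma$ with a cone in the deleted ball. The singular knot is $-J$, so the closed surface has weight $2g(\Sigma)-2-s(J)$. Apply Corollary \ref{cor:connected}.
\end{proof}

\section{The $s$-invariant and genus bound}\label{sec:invariant}

\begin{definition}
For knots $K_0,K_1\subset Y$ and a class $\beta$ of $2$-chains with boundary $K_1-K_0$, let $d(K_0,K_1;\beta)\in2\Z\cup\{-\infty\}$ be the infimum of the weights of connected singular cobordisms from $K_0$ to $K_1$ in the class $\beta$. For a marked knot, put
\[
s_Y^+(K,\alpha)=d(R,K;\alpha),\qquad s_Y^-(K,\alpha)=-d(K,R;-\alpha).
\]
\end{definition}

Weights add under composition, so $d$ satisfies the triangle inequality
\begin{equation}\label{eq:triangle}
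d(K_0,K_2;\beta+\beta')\le d(K_0,K_1;\beta)+d(K_1,K_2;\beta').
\end{equation}
By Lemma \ref{lem:slide}, (R1) and (R2), any Rasmussen invariant $\nu$ satisfies
\begin{equation}\label{eq:lipschitz}
\nu(K_1,\alpha+\beta)-\nu(K_0,\alpha)\le d(K_0,K_1;\beta).
\end{equation}

\begin{proposition}\label{prop:self}
If $K$ is a knot in an admissible class $h$, then
\[
d(K,K;a)\ge x(a)+2\langle a,h\rangle\qquad\text{for all } a\in H_2(Y).
\]
In particular, $d(K,K;0)=0$.
\end{proposition}

\begin{proof}
Let $\Sigma$ be a connected singular self-cobordism of $K$ in the class $a$. Stack $N$ copies and glue the ends. This gives a connected closed surface in $S^1\times Y$ of weight $Nw(\Sigma)$, in the class $Na+S^1\times h$. Apply Corollary \ref{cor:connected}, divide by $N$, and let $N\to\infty$. The product cobordism shows that $d(K,K;0)\le0$.
\end{proof}

\begin{proposition}\label{prop:sphere}
If $h$ is not admissible, then it contains a knot $K$ with $d(K,K;0)<0$.
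\end{proposition}

\begin{proof}
Let $Q$ be an embedded sphere with $\langle Q,h\rangle=n>0$. Since $Q$ is nonseparating, $h$ is represented by a knot $K$ meeting $Q$ in exactly $n$ points. Near $Q$, the annulus $I\times K$ consists of $n$ sheets $D\times\{z_i\}\subset D\times Q$, and we may assume that the points $z_i$ lie in a small disk. Fix $m\ge n$.

First add $m$ spheres $\{pt\}\times Q$ and resolve the $mn$ double points. This gives a smooth connected self-cobordism in the class $m[Q]$, of weight $2mn-2m$.

Next add instead $m$ such spheres with the opposite orientation. A single ball contains all the double points, and meets the immersed surface in $m+n$ disks. Their boundary is the negative Hopf link, with its components replaced by $m$ and $n$ untwisted parallel copies. Its mirror is the closure of a pure braid with $m+n$ strands and writhe $2mn$. Add $m+n-1$ negative crossings to the link to obtain a knot $J$. By (S3) applied to the mirror, $s(J)\le-2mn$. Replace the disks by the corresponding band cobordism and the cone on $J$. The result is a connected singular self-cobordism in the class $-m[Q]$, with Euler characteristic
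\[
2m-(m+n)-(m+n-1)+1=2-2n.
\]
Its weight is at most $2n-2-2mn$.

The composite of the two cobordisms has class $0$ and weight at most $2n-2-2m<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $h$ is not admissible, Proposition \ref{prop:sphere} and \eqref{eq:lipschitz} show that it carries no Rasmussen invariant.

Suppose $h$ is admissible. By Proposition \ref{prop:self} and \eqref{eq:triangle},
\[
d(K_0,K_1;\beta)+d(K_1,K_0;-\beta)\ge0.
\]
Neither term is $+\infty$, so both are finite. Thus $s_Y^\pm$ take values in $2\Z$, and they satisfy (R3).

A smooth connected cobordism $C$ between knots and its reverse both have weight $2g(C)$, so \eqref{eq:triangle} gives (R1). In the same way, the two annuli of Lemma \ref{lem:slide} give (R2). Taking $K_0=R$, and then $K_1=R$, in \eqref{eq:lipschitz} shows that $s_Y^-\le\nu\le s_Y^+$ for every Rasmussen invariant $\nu$. The axioms are preserved by averaging.

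The map $(t,y)\mapsto(1-t,y)$ is an orientation-preserving diffeomorphism from $I\times(-Y)$ to $I\times Y$. After reversing the orientation of the surface, it takes a cobordism from $R$ to $K$ in the class $\alpha$ to one from $K$ to $R$ in the class $-\alpha$. The weight is unchanged, by (S1). Hence $s^\pm_{-Y}=-s^\mp_Y$, which completes the proof of (1).

If $h$ is torsion, then $\langle a,h\rangle=0$ for all $a$. Proposition \ref{prop:self} then says that every connected singular self-cobordism of a knot in the class $h$ has nonnegative weight. The arguments above now apply to $\inf_\beta d(K_0,K_1;\beta)$, and prove (2).
\end{proof}

A connected surface bounded by a null homologous knot gives a cobordism of the same genus from $U$, by removing a disk and pulling its boundary to the other end of $I\times Y$. The genus bound stated in the introduction follows from (R1).

\begin{proof}[Proof of Theorem \ref{thm:compute}]
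(1) By (R1), the difference between $s_Y^+(K,\alpha+na)$ and $d(U,U;na)$ is bounded independently of $n$. Proposition \ref{prop:self} gives $d(U,U;na)\ge nx(a)$.

For the upper bound, take a norm-minimizing surface representing $a$, with $k$ components, and disjoint from $U$. A component $B$ has a neighborhood $B\times D$ in $I\times Y$. If $B$ is a sphere, take $n$ parallel copies. Otherwise choose $f\colon B\to S^1$ surjective on $\pi_1$, and take the connected $n$-fold cover
\[
\{(y,z)\in B\times S^1: z^n=f(y)\}\subset B\times D.
\]
Tube all these surfaces to $I\times U$. The resulting cobordism has class $na$ and weight at most $nx(a)+2k$.

(2) The $c$ bands give $s_Y^+(K,\alpha)\le c$. For the other inequality we may assume $c>0$. Let $F$ be a fiber, of genus $g$, and let $Z=R\cap F$ have $n\ge2$ points. Put $e=2g-2+2n$.

For a suitable complex structure on $F$, there is a meromorphic function $f$ of degree $n$ with simple poles at $Z$, and with $e$ simple critical points whose critical values have distinct real parts. The part of its graph lying over a large square $D\subset\mathbb{C}$ is a surface in $D\times F$. After a small isotopy its boundary is $\partial D\times Z$, and it differs from $D\times Z$ by the class $[F]$.

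Use the real part as the time coordinate. The graph is then a cobordism from the trivial braid to itself made of $e$ bands, each of which inserts a positive half twist. Orientation-preserving diffeomorphisms of $(F,Z)$ act transitively on the embedded arcs that join two points of $Z$ and otherwise avoid it. So we can arrange for the first band to be the half twist along any prescribed arc.

Carry this out near each of the $c$ given fibers, and attach the $c$ first bands before the others. We obtain a self-cobordism of $R$ in the class $c[F]$, made of $ce$ bands, which begins with the given cobordism from $R$ to $K$. The remaining part is connected, so $d(K,R;c[F]-\alpha)\le ce-c$. Since $Y$ is irreducible, $[R]$ is admissible. Proposition \ref{prop:self} and \eqref{eq:triangle} give
\[
ce=x(c[F])+2cn\le d(R,R;c[F])\le s_Y^+(K,\alpha)+ce-c.\qedhere
\]
\end{proof}

\section{A slice-Bennequin inequality}\label{sec:contact}

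We use Giroux's theory of convex surfaces \cite{Gir91,Gir01}; see also \cite[Section 4.8]{Gei}. An $\R$-invariant contact structure on $G\times\R$ is the kernel of a form $\beta+u\,dt$, where $\beta$ is a $1$-form and $u$ is a function on $G$ with
\[
\rho(\beta):=\beta\wedge du+u\,d\beta>0.
\]
Its dividing set is $\Gamma=\{u=0\}$. If $G$ is closed and has positive genus, then $\Gamma$ is nonempty. If moreover a neighborhood of $G\times\{0\}$ is tight, then no component of $\Gamma$ is contractible.

\begin{lemma}\label{lem:embed}
Let $G$ be a compact connected surface with boundary. Suppose that $G\times\R$ has an invariant contact structure whose dividing set is a nonempty union of properly embedded arcs. Then $G\times\R$ admits a contact embedding into the standard $S^3$.
\end{lemma}

\begin{proof}
Put $G_\pm=\{\pm u\ge0\}$. For each arc of $\Gamma$, take a hexagon and mark three alternate sides. Glue two of the marked sides to the copies of the arc in $G_+$ and $-G_-$, respecting orientations. This gives a connected surface $P$ with boundary. Let $\widehat P=P\cup(-P)$ be its double.

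For each arc, join $G_+\subset P$ to $G_-\subset-P$ by a band which runs through the hexagon in $P$ to the third marked side, and returns through the hexagon in $-P$. After shrinking slightly, we have an embedding $G\subset\widehat P$ such that $G$ meets $\partial P$ transversely along $\Gamma$ and $G\cap P=G_+$. Every component of $\widehat P\setminus G$ meets $\partial P$.

Extend $u$ to $\widehat P$ so that it vanishes transversely along $\partial P$ and nowhere else. Extend $\beta$ so that $\beta\wedge du>0$ along $\partial P$. Then $\rho(\beta)>0$ near $G\cup\partial P$. We correct it elsewhere using the identity
\[
\rho(\beta+u\eta)=\rho(\beta)+u^2d\eta.
\]
Choose a $2$-form $\omega_+\ge0$, compactly supported away from $G\cup\partial P$, such that $\rho(\beta)+u^2\omega_+>0$ everywhere. In each component of $\widehat P\setminus G$, fix an arc of $\partial P$. Choose a $2$-form $\omega_-\ge0$ of size $O(1/\epsilon)$, supported in strips of width $\epsilon$ about these arcs, which has the same integral as $\omega_+$ over each component. Since $u^2\omega_-=O(\epsilon)$, for small $\epsilon$ we have
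\[
\rho(\beta)+u^2(\omega_+-\omega_-)>0.
\]
By the choice of integrals, $\omega_+-\omega_-=d\eta$ with $\eta$ compactly supported in $\widehat P\setminus G$. So the contact structure extends to an invariant one on $\widehat P\times\R$ with dividing set $\partial P$.

The surface $P$ is obtained from a disk by attaching $1$-handles. By positive stabilization, it is the page of an open book supporting the standard contact $S^3$. The union of two pages is a convex copy of $\widehat P$ with dividing set $\partial P$. By Giroux's flexibility theorem, every invariant contact structure on $\widehat P\times\R$ with this dividing set, and the same positive region, embeds in a neighborhood of this convex surface.
\end{proof}

We also need a local formula for the self-linking number. Let $L$ be a transverse link and $\alpha$ a $2$-chain with boundary $L$. Choose a generic section $\sigma$ of $\xi$, and let $L^\sigma$ be the push-off of $L$ along it. Then
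\begin{equation}\label{eq:sl}
\slk(L,\alpha)=\alpha\cdot L^\sigma-\alpha\cdot\sigma^{-1}(0).
\end{equation}
Both terms are signed counts of points, so $\slk$ is multiplicative under finite covers. Moreover, if $L$ and $\alpha$ are modified inside a fixed region, the change in $\slk$ is determined by the data in that region.

\begin{proof}[Proof of Theorem \ref{thm:contact}]
We prove that
\begin{equation}\label{eq:bennequin}
w_+(\Sigma)\ge\slk(L,[\Sigma])
\end{equation}
for every singular surface $\Sigma\subset I\times Y$ whose boundary is a transverse link $\{1\}\times L$. For a smooth surface without closed components, this is the second assertion of the theorem. The first follows by capping off the unknot in a cobordism from $U$ to $K$, which lowers the weight by $1$.

Suppose that the defect $\slk(L,[\Sigma])-w_+(\Sigma)$ is positive. It is multiplicative under finite covers. Let $F$ be a fiber. The flow identifies the infinite cyclic cover of $Y$ with $F\times\R$, and the lifted contact structure is invariant. Since $\xi$ is tight, the dividing set $\Gamma\subset F$ has no contractible component.

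\emph{Step 1: unwrapping the circle.} Make $\Sigma$ transverse to $I\times F$. In the $N$-fold cyclic cover, cut along one lift of $I\times F$. This does not increase $w_+$. Push the two new boundary tangles around the corners into $\{1\}\times Y$. The boundary is again a link, and we make it transverse by a $C^0$-small isotopy supported near the cut.

All of this takes place in a collar of the fiber, and can be done in the same way for every $N$. By \eqref{eq:sl}, it changes $\slk$ by a constant. So for large $N$ we obtain a compact surface of positive defect in $I\times F\times\R$. We again call it $\Sigma$, and its boundary $L$.

\emph{Step 2: puncturing the dividing set.} After a small perturbation, we can choose a point $z_j$ on each component $\Gamma_j$ of $\Gamma$ such that $L$ misses $\{z_j\}\times\R$ and $\Sigma$ is transverse to $I\times\{z_j\}\times\R$.

Surface groups are residually finite, and each $\Gamma_j$ has infinite order in $\pi_1(F)$. So for any $N$ there is a regular connected cover $F'\to F$, of some degree $d$, in whose deck group every $\Gamma_j$ has order at least $N$. The preimage of $\Gamma_j$ has at most $d/N$ components. On each of them choose one lift of $z_j$, and let $G$ be the complement in $F'$ of small open disks around the chosen points.

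Lift $\Sigma$ and intersect it with $I\times G\times\R$. Push the new boundary circles into $\{1\}\times G\times\R$, and make them transverse by a small isotopy. Near each chosen point this is a copy of one fixed modification near some $z_j$. By Lemma \ref{lem:ops} and \eqref{eq:sl}, the defect drops by at most $cd/N$ in total, with $c$ independent of $N$ and $d$. Before the modification it was $d$ times a fixed positive number, so for large $N$ it stays positive.

\emph{Step 3: embedding.} The dividing set of $G$ consists of arcs. By Lemma \ref{lem:embed}, $G\times\R$ embeds in the standard $S^3$. We obtain a singular surface in $I\times S^3\subset B^4$ with transverse boundary and positive defect. This contradicts Lemma \ref{lem:ball}, and proves \eqref{eq:bennequin}.
\end{proof}

In particular, suppose a transverse knot $K$ in one of these contact manifolds has a genus $g$ Seifert surface, in the class $\alpha$, with $\slk(K,\alpha)=2g-1$. Then $s_Y^+(K,\alpha)=2g$, and the Seifert surface has minimal genus in its class in $I\times Y$.

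\section{Further directions}\label{sec:further}

We end with three questions which the arguments above leave open.

\begin{itemize}
\item Enumerating singular cobordisms gives upper bounds for $s_Y^+$ which are eventually sharp, but we cannot tell when the minimum has been reached. Is $s_Y^+$ computable? Already for $\rp3$, we do not know whether the average $s_Y$ agrees with the invariant of \cite{MW}.

\item Chen's invariant \cite{Chen} bounds the Euler characteristic of twisted orientable surfaces in $I\times\rp3$. That notion makes sense for any connected double cover $\widetilde Y\to Y$. Is there a theory in characteristic $2$, for every such cover, that gives better bounds than one gets from the oriented lift in $I\times\widetilde Y$?

\item The proof of Theorem \ref{thm:contact} removes a sparse set from a large finite cover and embeds what is left in the standard contact $S^3$. If this could be done for every universally tight contact structure, the conjecture of Hedden and Raoux would follow for all of them. We do not know whether it can.
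\end{itemize}

\end{document}
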